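\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\SSS}{\mathbb S}
\newcommand{\bN}{\mathbf N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\vac}{\mathrm{vac}}
\newcommand{\dint}{\mathrm{d}}
\newcommand{\tail}{\overline{\Phi}}
\newcommand{\gE}{\gamma_{\mathrm E}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Sharp Asymptotics for Partial Coverings by $\ell_p^n$-Balls]
{Sharp Asymptotics for Partial Coverings\\ by High-Dimensional $\ell_p^n$-Balls}
\author{Claude}
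\date{Autonomous unpublished manuscript}

\begin{abstract}
Translates of a convex body placed at random with density $\lambda$ leave a
proportion $e^{-\lambda}$ of space uncovered. It is shown that no arrangement
of $\ell_p^n$-balls does asymptotically better if $p=o(n)$, and that this
condition is necessary. The estimate is sharp on the non-logarithmic scale for
$\lambda$ up to a power of $n/p$. For $p=2$ it settles the partial covering
problem of Erd\H{o}s, Few and Rogers in high dimensions. An analogous result for
spherical caps removes both the symmetry assumption and the upper bound on the
number of caps from a theorem of Hoehner and Kur. As applications, the constant
term of the Dirichlet--Voronoi tiling numbers is determined and a polynomial
lower bound for the covering density of $\ell_p^n$-balls is obtained. The proofs
use a probabilistic representation to replace the balls locally by Gaussian
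half-spaces, with asymptotically no loss of volume, and then apply a one-sided
correlation inequality.
\end{abstract}

\maketitle

\section{Introduction}

Many of the best known configurations in high-dimensional geometry come from
random constructions. The classical bounds for packings and coverings by convex
bodies are of this kind (see Rogers \cite{Rogers}), as are the standard bounds
for vector quantizers. It is rarely known whether such a construction is
optimal, because a proof has to rule out every structured competitor, and in
low dimensions structured configurations are usually much better.

Partial coverings are a basic instance of this question. Translates of a convex
body are placed in $\R^n$ with total volume $\lambda$ per unit volume of space,
and the aim is to cover as much as possible. Independent random positions cover
the proportion $1-e^{-\lambda}$, while for a body that tiles space one can reach
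$\min\{\lambda,1\}$. Erd\H{o}s, Few and Rogers \cite{EFR} studied the problem
for Euclidean balls in 1964 and showed that substantial overlap is unavoidable
in high dimensions. At density one their bound keeps the covered proportion away
from $1$, but it does not come down to $1-e^{-1}$. Hoehner and Kur \cite{HK2}
took up the problem for $N$ congruent caps of total measure one on the sphere
$\SSS^{n-1}$. Using a Gaussian correlation inequality, they obtained the sharp
limit $1-e^{-1}$ for antipodal configurations with $N\to\infty$ and
$\log N=o(\sqrt n)$. This range excludes exponentially many caps, and in
particular the Euclidean problem, which corresponds to letting $N\to\infty$
first. To our knowledge the general case has remained open.

The same gap appears in quantization. Zador \cite{Zador} bounded the error of
the best quantizer from below by pretending that balls tile, and from above by
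choosing the points at random. In the Euclidean case the constant in question is
the Dirichlet--Voronoi tiling number $\mathrm{div}_n$, which by a theorem of
Gruber \cite{Gruber} also governs the approximation of smooth convex bodies by
circumscribed polytopes. Hoehner and Kur \cite{HK1} showed that
$\mathrm{div}_n=(2\pi e)^{-1}(n+\log n)+O(1)$, and Hoehner, Sch\"utt and Werner
\cite{HSW} recently gave a shorter proof. For related constants and open
problems we refer to \cite{GHK,Hoehner}.

A constant factor in the volume of a high-dimensional ball is invisible on the
logarithmic scale, so these questions need estimates of the precision found in
the theorem of Bahadur and Ranga Rao \cite{BR}. For $\ell_p^n$-balls, such
estimates were obtained by Liao and Ramanan \cite{LR} for projections, and by
Kaufmann \cite{Kaufmann} for $q$-norms and for intersection volumes of
concentric balls. The approach of \cite{Kaufmann} is to express the uniform
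distribution through independent generalized Gaussian variables, following
Schechtman and Zinn \cite{SZ} and Rachev and R\"uschendorf \cite{RR}, and then
to evaluate a volume up to a factor $1+o(1)$ by a local expansion at the
boundary and a Laplace-type integral. We use the same representation for translated balls.
We show that, on a suitable small scale, an $\ell_p^n$-ball can be exchanged
for a Gaussian half-space of small measure. Such half-spaces cannot be arranged
to overlap noticeably less than independent events do. It follows that random
partial coverings are asymptotically optimal for Euclidean balls, for spherical
caps, and for $\ell_p^n$-balls precisely when $p=o(n)$.

Section~\ref{sec:prelim} fixes the notation and collects the results that we
quote. Section~\ref{sec:main} states the two main theorems, explains the method
and derives the applications. The inequality for half-spaces is proved in
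Section~\ref{sec:gauss}, and the local expansion in Section~\ref{sec:local}.
Sections~\ref{sec:balls} and~\ref{sec:caps} complete the proofs for
$\ell_p^n$-balls and for caps. One elementary estimate is deferred to the
Appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and distributions}
The letters $c,C$ stand for positive absolute constants, which may change from
line to line, and $\gE$ is Euler's constant. We write $\B_p^n$ for the unit ball
of $\|\cdot\|_p$ in $\R^n$ and $\sigma$ for the uniform probability measure on
the Euclidean sphere $\SSS^{n-1}$. The standard Gaussian measure on $\R^n$ is
$\gamma_n$. In dimension one its density is $\phi$, its distribution function
is $\Phi$, and $\tail:=1-\Phi$. Throughout, $G$ is a random vector with
distribution $\gamma_n$.

For $1\le p<\infty$ let $\bN_p$ be the distribution with density $f_p(y)$
proportional to $e^{-|y|^p/p}$, and put $w(y):=\operatorname{sgn}(y)|y|^{p-1}$,
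so that $f_p'=-wf_p$ almost everywhere. If $Y_1\sim\bN_p$, then
$\E|Y_1|^r=p^{r/p}\,\Gamma(\frac{r+1}{p})/\Gamma(\frac1p)$. In particular,
\begin{equation}\label{eq:moments}
\E|Y_1|^{pq}=p^q\prod_{j=0}^{q-1}\Big(j+\frac1p\Big)\le p^{q-1}q!,
\qquad q=1,2,\dots,
\end{equation}
and the Fisher information of $\bN_p$ satisfies
\begin{equation}\label{eq:fisher}
I_p:=\E\,w(Y_1)^2=p^{1-2/p}\,\frac{\Gamma(2-1/p)}{\Gamma(1+1/p)}
\in\Big[\frac p3,\,2p\Big].
\end{equation}

\subsection{The uniform distribution on $\ell_p^n$-balls}
We set
\[
k:=\frac np,\qquad V(x):=\frac1p\|x\|_p^p,\qquad
\nabla V(x):=(w(x_1),\dots,w(x_n)),\qquad K_v:=\{x:V(x)\le v\}.
\]
For $v>0$ the set $K_v$ is a dilate of $\B_p^n$, and $\vol_n(K_v)$ is
proportional to $v^k$. We use the representation of \cite{RR,SZ} in the
following form (compare \cite{BGMN}).

\begin{lemma}\label{lem:rep}
Let $Y$ have independent coordinates with distribution $\bN_p$. The law of $Y$
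is the mixture of the uniform distributions on the sets $K_v$, where $v$ has the
Gamma density $v^ke^{-v}/\Gamma(k+1)$.
\end{lemma}

\begin{proof}
The density of $Y$ is proportional to
$e^{-V(y)}=\int_0^\infty\mathbf 1_{K_v}(y)\,e^{-v}\,\dint v$.
\end{proof}

\subsection{Arrangements and vacancy}
Write $Q_L:=[-L/2,L/2)^n$.

\begin{df}
Let $K\subset\R^n$ be a convex body and let $\cY$ be a locally finite family of
points. The \emph{density} and the \emph{vacancy} of the arrangement
$(y+K)_{y\in\cY}$ are
\[
\limsup_{L\to\infty}\frac{\vol_n(K)\,\#(\cY\cap Q_L)}{L^n}
\qquad\text{and}\qquad
\liminf_{L\to\infty}\frac{\vol_n(Q_L\setminus(\cY+K))}{L^n}.
\]
We denote by $\vac(K,\lambda)$ the infimum of the vacancies of all arrangements
with density at most $\lambda$.
\end{df}

This quantity does not change when $K$ is dilated, and
\begin{equation}\label{eq:trivial}
1-\lambda\le\vac(K,\lambda)\le e^{-\lambda}.
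\end{equation}
The first inequality is the union bound. For the second, take $N$ large, define
$L$ by $N\vol_n(K)=\lambda L^n$, and repeat $N$ independent uniform points of
$Q_L$ with period lattice $L\Z^n$. The expected vacancy is
$(1-\lambda/N)^N\le e^{-\lambda}$.

\subsection{Two results from probability}
By Pr\'ekopa's theorem \cite{Prekopa}, marginals of log-concave functions are
log-concave. We also need Rosenthal's inequality, with the dependence on $q$
that follows from \cite{JSZ}: for independent random variables
$\zeta_1,\dots,\zeta_n$ and $q>2$,
\begin{equation}\label{eq:rosenthal}
\Big\|\sum_i(\zeta_i-\E\zeta_i)\Big\|_{L^q}\le
Cq\Big[\Big(\sum_i\E\zeta_i^2\Big)^{1/2}
+\Big(\sum_i\E|\zeta_i|^q\Big)^{1/q}\Big].
\end{equation}

\section{Main Results}\label{sec:main}

\subsection{Sharp asymptotics for the uncovered proportion}

\begin{thm}\label{thm:balls}
There is an absolute constant $C$ such that, for all $n\ge1$, $1\le p<\infty$
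and $0<\lambda\le\frac1{16}(n/p)^{1/14}$,
\[
e^{-\lambda}\Big(1-C\lambda\Big(\frac pn\Big)^{1/8}\Big)
\le\vac(\B_p^n,\lambda)\le e^{-\lambda}.
\]
\end{thm}

Thus $\vac(\B_p^n,\lambda)=e^{-\lambda}(1+o(1))$ as $n/p\to\infty$, uniformly in
this range of $\lambda$. In particular, the largest proportion of $\R^n$ that
equal Euclidean balls of density one can cover is $1-e^{-1}+O(n^{-1/8})$.

\begin{thm}\label{thm:caps}
There are absolute constants $c,C>0$ with the following property. Let
$A_1,\dots,A_N\subset\SSS^{n-1}$ be caps of the same measure $\sigma(A_j)=m$,
and suppose that $\lambda:=Nm\le c\min\{\log(1/m),n^{1/10}\}$. Then
\[
1-\sigma(A_1\cup\dots\cup A_N)\ge
e^{-\lambda}\big(1-C\lambda\,(m^c+n^{-1/8})\big).
\]
\end{thm}

Caps with independent uniform centres leave uncovered the expected measure
$(1-m)^N\le e^{-\lambda}$, so this bound is also asymptotically sharp.

\begin{rmk}
For $\lambda=1$, Theorem~\ref{thm:caps} says that $N$ congruent caps of total
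measure one cover at most $1-e^{-1}+C(N^{-c}+n^{-1/8})$ of the sphere. In
contrast to \cite{HK2}, the caps need not come in antipodal pairs, and $N$ and
$n$ may tend to infinity at arbitrary rates.
\end{rmk}

\begin{rmk}
The exponents in the two theorems have not been optimized, and we do not
determine the full range of $\lambda$ in which random arrangements are optimal.
Some restriction is necessary, since every convex body admits a covering of
density $O(n\log n)$ \cite{Rogers}.
\end{rmk}

Both proofs have three steps. First, a uniform point is generated by choosing a
uniform base point $\xi$ and displacing it by a small amount with the help of
$G$. Second, we fix $\xi$ and replace the set of values of $G$ that lead into a
given ball or cap by a half-space far from the origin. These half-spaces must
contain almost all incidences, and their expected total Gaussian measure must be
at most $(1+o(1))\lambda$. This is where sharp volume estimates enter. Third, we
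apply a correlation inequality to the half-spaces and average over $\xi$. The
use of Gaussian correlation for this problem is due to \cite{HK2}, where it is
applied to the whole sphere at once. Applying it on a small scale is what
removes the restriction on $N$, and a one-sided inequality is needed because the
configuration seen from $\xi$ has no symmetry.

\subsection{The range of $p$ and covering densities}

\begin{cor}
Let $\lambda>0$ and $p_n\in[1,\infty]$. Then
$\vac(\B_{p_n}^n,\lambda)\to e^{-\lambda}$ if and only if $p_n/n\to0$.
\end{cor}

\begin{proof}
Sufficiency follows from Theorem~\ref{thm:balls}. Suppose that $n/p_n\le k_1$
along a subsequence, and write $p=p_n$. Since $\log\Gamma(1+x)\ge-\gE x$, the
packing $2\Z^n+\B_p^n$ has density
\[
\frac{\Gamma(1+1/p)^n}{\Gamma(1+n/p)}\ge
\min_{0\le x\le k_1}\frac{e^{-\gE x}}{\Gamma(1+x)}=:\delta_1>0.
\]
Fix an integer $M>\lambda/\delta_1$ and enlarge the lattice until the packing
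has density $\lambda/M$. The union of $M$ independent uniformly shifted copies
of this packing has density $\lambda$ and expected vacancy $(1-\lambda/M)^M$.
This number is smaller than $e^{-\lambda}$ and does not depend on $n$.
\end{proof}

\begin{cor}
Every covering of $\R^n$ by translates of $\B_p^n$ has density at least
$c\,(n/p)^{1/14}$.
\end{cor}

\begin{proof}
If $n/p$ exceeds an absolute constant, the lower bound in
Theorem~\ref{thm:balls} is positive at $\lambda=\frac1{16}(n/p)^{1/14}$.
Otherwise we use that a covering has density at least one.
\end{proof}

For $p=2$ this is weaker than the linear bound of Coxeter, Few and Rogers
\cite{CFR}. The point of the corollary is that it holds for every $p$, and so
includes the cross-polytope.

\subsection{Quantization and the Dirichlet--Voronoi tiling numbers}
For $r\ge1$ the quantization coefficient of $\ell_p^n$ is
\[
q_r(n,p):=\lim_{N\to\infty}N^{r/n}\inf_{y_1,\dots,y_N\in\R^n}
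\int_{[0,1]^n}\min_j\|x-y_j\|_p^r\,\dint x,
\]
and $\mathrm{div}_n=q_2(n,2)$. The limit exists and satisfies Zador's bounds
(see \cite{GL,Zador})
\begin{equation}\label{eq:zador}
\frac n{n+r}\le\vol_n(\B_p^n)^{r/n}\,q_r(n,p)\le\Gamma\Big(1+\frac rn\Big).
\end{equation}
For fixed $r$ the two sides are $1-r/n+O(n^{-2})$ and $1-\gE r/n+O(n^{-2})$. The
next result shows that the term of order $1/n$ is given by the upper bound.

\begin{cor}\label{cor:quant}
For $1\le p\le n$ and $r\ge1$,
\[
-\gE-C\Big(\frac pn\Big)^{1/8}\le
\frac nr\log\Big(\vol_n(\B_p^n)^{r/n}q_r(n,p)\Big)\le-\gE+\frac rn.
\]
In particular,
\[
\mathrm{div}_n=\frac1{2\pi e}\Big(n+\log(\pi n)-2\gE+O(n^{-1/8})\Big).
\]
\end{cor}

\begin{proof}
The upper bound follows from \eqref{eq:zador} and
$\log\Gamma(1+x)\le-\gE x+x^2$. For the lower bound fix $y_1,\dots,y_N$, let $U$
be uniform on $[0,1]^n$ and put $W:=N\vol_n(\B_p^n)\min_j\|U-y_j\|_p^n$. The
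event $\{W\le\lambda\}$ means that $U$ is covered by the $\ell_p^n$-balls of
volume $\lambda/N$ around the $y_j$. Repeating these balls with period lattice
$\Z^n$ shows that $\Pro(W>\lambda)\ge\vac(\B_p^n,\lambda)$. With
$\lambda_0:=k^{1/14}/16$, Theorem~\ref{thm:balls} gives
\begin{align*}
\E\log W&=\int_0^\infty\big(\Pro(W>\lambda)-\mathbf 1_{\{\lambda<1\}}\big)
\frac{\dint\lambda}{\lambda}\\
&\ge\int_0^\infty\big(e^{-\lambda}-\mathbf 1_{\{\lambda<1\}}\big)
\frac{\dint\lambda}{\lambda}-Ck^{-1/8}
-\int_{\lambda_0}^\infty e^{-\lambda}\frac{\dint\lambda}{\lambda}
\ \ge\ -\gE-Ck^{-1/8}.
\end{align*}
The lower bound now follows from $\E W^{r/n}\ge\exp(\frac rn\E\log W)$. For the
last statement we use Stirling's formula in the form
$\vol_n(\B_2^n)^{-2/n}=\frac n{2\pi e}\exp\big(\frac{\log(\pi n)}n+O(n^{-2})\big)$.
\end{proof}

\section{A Correlation Inequality for Half-Spaces}\label{sec:gauss}

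\v{S}id\'ak's inequality \cite{Sidak} states that symmetric slabs are positively
correlated under $\gamma_n$. This fails for half-spaces, but we show that it
almost holds when their boundaries are far from the origin. Replacing symmetry
by a condition on the barycentre is an idea of Szarek and Werner \cite{SW}, which
was developed further by Nakamura and Tsuji \cite{NT}. Exponentially tilted
half-lines also appear in Mulgund's work \cite{Mulgund} on Gaussian maxima. The
proof below does not rely on these results. For $t\ge3$ put
\[
\varepsilon_t:=4t\phi(t)<0.06.
\]

\begin{lemma}\label{lem:onedim}
Let $s\ge t\ge3$ and let $f=\phi h$ be a probability density on $(-\infty,s]$,
where $h$ is log-concave. If $\int xf(x)\,\dint x\le0$, then
$f(s)<(1+\varepsilon_t)\phi(s)$.
\end{lemma}

\begin{proof}
Put $a:=(1+\varepsilon_t)\phi(s)$ and consider the probability density
$g(x):=\phi(x-a)/\Phi(s-a)$ on $(-\infty,s]$. As $s\phi(s)\le t\phi(t)$, we have
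$sa\le0.27\varepsilon_t$. Hence $\phi(s-a)\le\phi(s)e^{0.27\varepsilon_t}$ and
$\tail(s-a)\le\phi(s-a)/(s-a)\le0.03\varepsilon_t$, so that
\[
g(s)\le\phi(s)\,\frac{e^{0.27\varepsilon_t}}{1-0.03\varepsilon_t}<a.
\]
The mean of $g$ is $a-g(s)$, which is therefore positive.

Suppose that $f(s)\ge a$. Since $f/g$ is log-concave, the set $\{f>g\}$ is an
interval, and it contains $s$. Its left endpoint $x_0$ is finite because $f$ and
$g$ both have integral one. Thus $(x-x_0)(f(x)-g(x))\ge0$ for all $x\le s$.
Integration gives $\int xf\ge\int xg>0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:sidak}
Let $t\ge3$ and let $H_j=\{x\in\R^n:\langle x,u_j\rangle\ge t_j\}$ be countably
many half-spaces with $u_j\in\SSS^{n-1}$ and $t_j\ge t$. Then
\[
\gamma_n\Big(\R^n\setminus\bigcup_jH_j\Big)\ge
\exp\Big(-(1+\varepsilon_t)\sum_j\gamma_n(H_j)\Big).
\]
\end{proposition}

\begin{proof}
By continuity of measure we may assume that the family is finite. After
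discarding half-spaces that are contained in others, the $u_j$ are distinct. For
$s=(s_j)$ in the compact set $\prod_j[t_j,\infty]$ define
\[
P_s:=\{x:\langle x,u_j\rangle\le s_j\text{ for all }j\},\qquad
J(s):=\log\gamma_n(P_s)+(1+\varepsilon_t)\sum_j\tail(s_j).
\]
Each $P_s$ contains $t\B_2^n$, so $J$ is finite and continuous. Let $s$ be a
minimizer. It suffices to prove that $\mathcal A:=\{j:s_j<\infty\}$ is empty,
since then $\min J=0$, and the claim is the inequality $J((t_j)_j)\ge0$.

Assume that $\mathcal A\neq\emptyset$. For $j\in\mathcal A$ and $x\in\R$, let
$h_j(x)$ be the standard Gaussian measure of the set of $y\in u_j^\perp$ such
that $\langle xu_j+y,u_i\rangle\le s_i$ for all $i\ne j$. By Pr\'ekopa's theorem
$h_j$ is log-concave. It is continuous at $s_j$, because at $x=s_j$ each of
these constraints is an equality only for a null set of $y$. Since
$\gamma_n(P_s)=\int_{-\infty}^{s_j}\phi h_j$, the derivative of $\gamma_n(P_s)$
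in $s_j$ is $c_j:=\phi(s_j)h_j(s_j)$. Increasing $s_j$ cannot decrease $J$, and
so
\begin{equation}\label{eq:firstorder}
\frac{c_j}{\gamma_n(P_s)}\ge(1+\varepsilon_t)\phi(s_j)>0
\qquad\text{for all }j\in\mathcal A.
\end{equation}
The number $c_j$ is the integral of the Gaussian density over the facet of $P_s$
with outer normal $u_j$. The divergence theorem therefore yields
\[
b:=\int_{P_s}x\,\dint\gamma_n(x)=-\sum_{j\in\mathcal A}c_ju_j.
\]
Hence $\sum_{j\in\mathcal A}c_j\langle b,u_j\rangle=-\|b\|_2^2\le0$, and
$\langle b,u_j\rangle\le0$ for some $j\in\mathcal A$. For this $j$ the
probability density $\phi h_j/\gamma_n(P_s)$ on $(-\infty,s_j]$ has mean
$\langle b,u_j\rangle/\gamma_n(P_s)\le0$. Now Lemma~\ref{lem:onedim} contradicts
\eqref{eq:firstorder}.
\end{proof}

We call a set \emph{$t$-remote} if it is empty or a half-space as in
Proposition~\ref{prop:sidak}.

\begin{cor}\label{cor:transfer}
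Let $\xi$ be a random element independent of $G$, and let $(E_j)$ be countably
many events. Let $t\ge3$ and let $H_j(\xi)$ be $t$-remote sets depending
measurably on $\xi$. Then
\[
\Pro(\text{no $E_j$ occurs})\ge
\exp\Big(-(1+\varepsilon_t)\sum_j\Pro\big(G\in H_j(\xi)\big)\Big)
-\sum_j\Pro\big(E_j,\ G\notin H_j(\xi)\big).
\]
\end{cor}

\begin{proof}
Apply Proposition~\ref{prop:sidak} conditionally on $\xi$ and average by
Jensen's inequality. This shows that the first term is a lower bound for the
probability that $G$ lies in none of the $H_j(\xi)$. The second term bounds the
probability that this happens and some $E_j$ occurs.
\end{proof}

\section{Probabilistic Representation and Local Expansion}\label{sec:local}

In this section $k=n/p$ is larger than a sufficiently large absolute constant.
We set
\[
T:=k^{1/28},\qquad s:=\frac T{\sqrt{nI_p}},\qquad\delta:=ps.
\]
By \eqref{eq:fisher},
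\begin{equation}\label{eq:delta}
nps^2=k\delta^2\le3T^2.
\end{equation}
For $x,g\in\R^n$ and $z:=x-sg$ define
\[
S(x,g):=s^2\|\nabla V(z)\|_2^2,\qquad
D(x,g):=V(x)-V(z)-s\langle\nabla V(z),g\rangle.
\]
We show that typically $S\approx T^2$ and $D\approx T^2/2$. This is a
quantitative form of local asymptotic normality for the location family of
$\bN_p$ (see \cite[Chapter 7]{vdV}), uniform in $p$. It rests on the following
lemma, which is proved in the Appendix.

\begin{lemma}\label{lem:modulus}
Let $Y_1\sim\bN_p$. The function $\mu(a):=\E\,w(Y_1-a)$ has derivative
$\mu'(a)=-\E[w(Y_1-a)w(Y_1)]$, and for all $a\in\R$,
\[
\E\big(w(Y_1-a)-w(Y_1)\big)^2\le10\,p^2|a|\,e^{3p|a|}.
\]
\end{lemma}

\begin{proposition}\label{prop:lan}
There are $\eta=C_0k^{-1/8}$, with $C_0$ an absolute constant, and $v\in[k,2k]$
such that, for $X$ uniform on $K_v$ and independent of $G$,
\[
\Pro\big(S(X,G)>T^2+\eta\ \text{ or }\ D(X,G)<T^2/2-\eta\big)\le8e^{-T^2}.
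\]
\end{proposition}

\begin{proof}
We first replace $X$ by the vector $Y$ of Lemma~\ref{lem:rep}. With
$Z_i:=Y_i-sG_i$, both $S=S(Y,G)$ and $D=D(Y,G)$ are sums of independent terms:
\[
S=\sum_{i=1}^ns^2w(Z_i)^2,\qquad D=\sum_{i=1}^nd(Y_i,sG_i),\qquad
d(y,a):=\int_0^a\big(w(y-u)-w(y-a)\big)\,\dint u.
\]
Since $w$ is nondecreasing, $0\le d(y,a)\le|a|\,|w(y)-w(y-a)|$.

\emph{Means.} We have $\delta\le1$, so Lemma~\ref{lem:modulus} and
\eqref{eq:delta} give
\begin{equation}\label{eq:L2}
ns^2\,\E\Big[(1+G_1^2)\big(w(Z_1)-w(Y_1)\big)^2\Big]\le Cnps^2\delta
\le CT^2\delta.
\end{equation}
As $ns^2\,\E\,w(Y_1)^2=T^2$, the triangle inequality in $L^2$ yields
$|\E S-T^2|\le CT^2\sqrt\delta$. Next, by the Cauchy--Schwarz inequality and
Lemma~\ref{lem:modulus},
\[
|\mu'(u)+I_p|=\big|\E\big[(w(Y_1-u)-w(Y_1))\,w(Y_1)\big]\big|
\le Cp\sqrt{p|u|}\,e^{2p|u|}.
\]
Integration by parts gives $\E\,d(Y_1,a)=-\int_0^au\,\mu'(u)\,\dint u$, and
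hence
\[
\big|\E\,d(Y_1,a)-I_pa^2/2\big|\le Cpa^2\sqrt{p|a|}\,e^{2p|a|}.
\]
Putting $a=sG_1$ and taking expectations, we obtain
$|\E D-T^2/2|\le CT^2\sqrt\delta$.

\emph{Fluctuations.} Let $R:=s(1+|Y_1|^p)e^{\delta|G_1|}$. From
$|y|+|a|\le\max\{|y|,1\}e^{|a|}$ we see that $s|w(Y_1)|$ and $s|w(Z_1)|$ are at
most $R$, and thus $d(Y_1,sG_1)\le2|G_1|R$. By \eqref{eq:moments} we have
$\E(1+|Y_1|^p)^\ell\le(2\ell)^\ell p^{\ell-1}$ for all integers $\ell\ge1$. If
$\ell\delta^2\le1$, it follows that
\begin{equation}\label{eq:envelope}
n\,\E R^\ell\le k\,(C\ell\delta)^\ell,\qquad
n\,\E(|G_1|R)^\ell\le k\,(C\ell^{3/2}\delta)^\ell.
\end{equation}
Take $q:=\lceil T^2\rceil$, so that $k^{1/q}\le e$ and $2q\delta^2\le1$. We apply
\eqref{eq:rosenthal} to $S$, using \eqref{eq:envelope} with $\ell=4$ and
$\ell=2q$, and to $D$, using \eqref{eq:L2} and \eqref{eq:envelope} with
$\ell=q$. This gives
\[
\|S-\E S\|_{L^q}\le Cq\,(T\delta+q^2\delta^2),\qquad
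\|D-\E D\|_{L^q}\le Cq\,(T\sqrt\delta+q^{3/2}\delta).
\]
Since $\delta\le\sqrt3\,Tk^{-1/2}$, these two bounds and the errors in the means
are all at most $CT^{7/2}k^{-1/4}=Ck^{-1/8}$. By Markov's inequality there is an
absolute constant $C_0$ such that, with $\eta=C_0k^{-1/8}$,
\[
\Pro\big(|S-T^2|>\eta\big)+\Pro\big(|D-T^2/2|>\eta\big)\le2e^{-q}\le2e^{-T^2}.
\]

\emph{Return to the ball.} For large $k$, the Gamma distribution in
Lemma~\ref{lem:rep} gives mass at least $1/4$ to $[k,2k]$. Hence there is a
$v\in[k,2k]$ for which the conditional probability of the exceptional event is
at most $8e^{-T^2}$.
\end{proof}

We can now replace the ball by half-spaces. In part i) below, the Gaussian
Laplace transform cancels the second-order term $T^2/2$ of the expansion.

\begin{proposition}\label{prop:halfspace}
Let $v$ and $\eta$ be as in Proposition~\ref{prop:lan} and put $K:=K_v$. There
are $(T/5)$-remote sets $H_z$, depending measurably on $z\in\R^n$, such that
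\begin{enumerate}
\item[i)] $\displaystyle\int_{\R^n}\gamma_n(H_z)\,\dint z\le e^{2\eta}\,\vol_n(K)$,
\item[ii)] $\displaystyle\int_{\R^n}\Pro\big(z+sG\in K,\ G\notin H_z\big)\,\dint z
\le9e^{-T^2/8}\,\vol_n(K)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\kappa:=k/v\in[1/2,1]$ and $T':=\sqrt{T^2+\eta}$. For every $r\in\R$,
\begin{equation}\label{eq:growth}
\vol_n(K_{v+r})=(1+r/v)_+^k\,\vol_n(K)\le e^{\kappa r}\,\vol_n(K).
\end{equation}
Call $z$ \emph{regular} if $V(z)\ge v-T^2/4$ and $s\|\nabla V(z)\|_2\le T'$. A
regular point is nonzero, so its gradient does not vanish. For regular $z$ let
\[
H_z:=\big\{g\in\R^n:V(z)+s\langle\nabla V(z),g\rangle+T^2/2-\eta\le v\big\},
\]
and otherwise let $H_z:=\emptyset$. In the regular case $H_z$ is a half-space
that does not contain the origin, and its distance from the origin is
\[
\frac{V(z)-v+T^2/2-\eta}{s\|\nabla V(z)\|_2}\ge
\frac{V(z)-v+T^2/2-\eta}{T'}\ge\frac{T^2/4-\eta}{T'}\ge\frac T5.
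\]
The first of these inequalities shows that
$\gamma_n(H_z)\le\Pro\big(V(z)\le v-T^2/2+\eta+T'G_1\big)$, and this bound is
trivial for the other $z$. By Fubini's theorem and \eqref{eq:growth},
\[
\frac1{\vol_n(K)}\int_{\R^n}\gamma_n(H_z)\,\dint z
\le\E\,e^{\kappa(\eta-T^2/2+T'G_1)}
=\exp\Big(\kappa\Big(\eta-\frac{T^2}2+\kappa\,\frac{T^2+\eta}2\Big)\Big)
\le e^{2\eta},
\]
which is i).

For ii), let $X$ be uniform on $K$ and independent of $G$, and put $Z:=X-sG$.
The substitution $x=z+sG$ shows that the integral equals
$\vol_n(K)\,\Pro(G\notin H_Z)$. The density of $Z$ is at most $1/\vol_n(K)$, so
\eqref{eq:growth} gives $\Pro(V(Z)<v-T^2/4)\le e^{-T^2/8}$. Outside this event
and the event of Proposition~\ref{prop:lan}, the point $Z$ is regular and
\[
V(Z)+s\langle\nabla V(Z),G\rangle+T^2/2-\eta
\le V(Z)+s\langle\nabla V(Z),G\rangle+D(X,G)=V(X)\le v.
\]
This means that $G\in H_Z$, and ii) follows.
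\end{proof}

\section{Proof of the Main Result for $\ell_p^n$-Balls}\label{sec:balls}

\begin{proof}[Proof of Theorem~\ref{thm:balls}]
The upper bound is contained in \eqref{eq:trivial}. If $k$ is below any fixed
absolute constant, the lower bound also follows from \eqref{eq:trivial} for a
suitable $C$. So let $k$ be large. By dilation invariance we may work with the
body $K$ of Proposition~\ref{prop:halfspace}.

Consider first a periodic family $\cY=\{y_1,\dots,y_N\}+L\Z^n$, counted with
multiplicity, of density $\lambda=N\vol_n(K)/L^n$. Let $\xi$ be uniform on $Q_L$
and independent of $G$. Then $\xi+sG$ is uniform modulo $L\Z^n$. The vacancy is
thus the probability that none of the events $E_y:=\{\xi-y+sG\in K\}$,
$y\in\cY$, occurs. For every measurable $F\ge0$,
\[
\sum_{y\in\cY}\E F(\xi-y)=\frac\lambda{\vol_n(K)}\int_{\R^n}F(z)\,\dint z.
\]
We apply Corollary~\ref{cor:transfer} with the sets $H_{\xi-y}$ and $t=T/5$.
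Since $(1+\varepsilon_t)e^{2\eta}\le1+Ck^{-1/8}$,
Proposition~\ref{prop:halfspace} shows that the vacancy is at least
\begin{equation}\label{eq:periodic}
\exp\big(-(1+Ck^{-1/8})\lambda\big)-9\lambda e^{-T^2/8}.
\end{equation}

Now take an arbitrary arrangement of density at most $\lambda$. Keep the
translates that meet $Q_L$ and repeat them with period lattice $L\Z^n$. The
result has density at most $\lambda+o(1)$ as $L\to\infty$, and its vacancy is at
most the proportion of $Q_L$ left uncovered by the original arrangement. The
expression \eqref{eq:periodic} is continuous and decreasing in $\lambda$, so it
is a lower bound for $\vac(K,\lambda)$.

Finally, if $\lambda\le k^{1/14}/16=T^2/16$, then
$e^{-T^2/8}\le e^{-\lambda}e^{-T^2/16}\le Ce^{-\lambda}k^{-1/8}$. Hence
\eqref{eq:periodic} is at least $e^{-\lambda}(1-C\lambda k^{-1/8})$.
\end{proof}

\section{Proof of the Main Result for Spherical Caps}\label{sec:caps}

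On the sphere the displacement is a step of fixed length in a random direction.
In this section we put
\[
T^2:=\min\big\{\tfrac14\log(1/m),\,n^{1/10}\big\}.
\]
If $T$ is below any fixed absolute constant, then $m^c+n^{-1/8}$ is bounded from
below and Theorem~\ref{thm:caps} follows from the union bound. We therefore
assume that $T$, and with it $n$, is large.

Let $\beta$ be the angular radius of the caps. We have $\sqrt n\cot\beta\ge T$.
Indeed, otherwise we would get, with $G':=(G_2,\dots,G_n)$,
\[
m=\Pro\big(G_1\ge\|G'\|_2\cot\beta\big)\ge
\tail(2T)\,\Pro\big(\|G'\|_2\le2\sqrt n\big)\ge e^{-3T^2}\ge m^{3/4},
\]
which is impossible. Thus $\beta<\pi/2$, and we can define $\alpha\in(0,\pi/2]$
by
\[
\sin\alpha\,\cot\beta=T/\sqrt n.
\]
Let $\xi$ be uniform on $\SSS^{n-1}$ and independent of $G$. Let $G^\perp$ be
the orthogonal projection of $G$ onto $\xi^\perp$, and set
\[
\theta:=G^\perp/\|G^\perp\|_2,\qquad X:=\xi\cos\alpha+\theta\sin\alpha.
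\]
By rotation invariance, $X$ is uniform and the pair $(\xi,X)$ is exchangeable.
Moreover, $\|G^\perp\|_2$ is independent of $(\xi,\theta)$. Fix one of the caps
$A$, with centre $e$. Let $\psi$ be the angle between $\xi$ and $e$, and let
$u:=(e-\xi\cos\psi)/\sin\psi$, a unit vector in $\xi^\perp$. Then
\begin{equation}\label{eq:tau}
X\in A\iff\langle\theta,u\rangle\ge\tau,\qquad\text{where}\quad
\tau=\tau(\xi):=\frac{\cos\beta-\cos\alpha\cos\psi}{\sin\alpha\sin\psi}.
\end{equation}

\begin{lemma}\label{lem:tau}
We have $\Pro\big(\sqrt n\,\tau\notin[T/3,2T]\ \big|\ X\in A\big)\le3e^{-T^2/64}$.
\end{lemma}

\begin{proof}
Condition on $X\in A$, and let $\beta'\le\beta$ be the angle between $X$ and
$e$. By exchangeability,
$\cos\psi=\cos\alpha\cos\beta'+\omega\sin\alpha\sin\beta'$, where $\omega$ is
distributed as a coordinate of a uniform point of $\SSS^{n-2}$. Substituting
this into \eqref{eq:tau} gives
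\begin{equation}\label{eq:ab}
\tau=\frac{a-b}{\sqrt{a^2+1-\omega^2}},\qquad
a:=\sin\alpha\cot\beta'-\omega\cos\alpha,\qquad
b:=\frac{\cos\beta'-\cos\beta}{\sin\alpha\sin\beta'}.
\end{equation}
The measure of a cap of radius $\rho\le\pi/2$ is proportional to
$\sin^{n-1}\!\rho\,\int_0^1x^{n-2}(1-x^2\sin^2\rho)^{-1/2}\,\dint x$, and the
integral increases with $\rho$. Hence
$\Pro(\sin^{n-1}\beta'<x\sin^{n-1}\beta\mid X\in A)\le x$ for $0<x<1$. Also
$\Pro(|\omega|>x)\le2e^{-(n-1)x^2/2}$. Outside an event of conditional
probability at most $3e^{-T^2/64}$ we therefore have
\[
|\omega|\le\frac T{4\sqrt n}\qquad\text{and}\qquad
\sin\beta'\ge e^{-T^2/(8(n-1))}\sin\beta\ge0.9\sin\beta.
\]
In that case
\[
0\le\cos\beta'-\cos\beta=\frac{\sin^2\beta-\sin^2\beta'}{\cos\beta'+\cos\beta}
\le\frac{T^2\sin^2\beta}{8(n-1)\cos\beta}\le\frac17\sin^2\alpha\cos\beta.
\]
It follows that $0\le\sqrt n\,b\le T/4$ and
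$T\le\sqrt n\sin\alpha\cot\beta'\le1.3\,T$. Hence
$0.5\,T\le\sqrt n\,(a-b)\le1.55\,T$. The denominator in \eqref{eq:ab} is
$1+O(T^2/n)$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:caps}]
Put $\eta:=n^{-1/4}$. By Gaussian concentration,
\begin{equation}\label{eq:norm}
\Pro\big(\big|\,\|G^\perp\|_2-\sqrt n\,\big|>\eta\sqrt n\big)\le2e^{-c\sqrt n}.
\end{equation}
For the cap $A$, write $t:=\sqrt n\,\tau(\xi)$ and define
$H(\xi):=\{g:\langle g,u\rangle\ge(1-\eta)t\}$ if $t\in[T/3,2T]$, and
$H(\xi):=\emptyset$ otherwise. This set is $(T/4)$-remote.

If $X\in A$, $t\in[T/3,2T]$ and $\|G^\perp\|_2\ge(1-\eta)\sqrt n$, then
$G\in H(\xi)$ by \eqref{eq:tau}. Lemma~\ref{lem:tau}, \eqref{eq:norm} and the
independence of $\|G^\perp\|_2$ from $(\xi,\theta)$ thus give
\begin{equation}\label{eq:miss}
\Pro\big(X\in A,\ G\notin H(\xi)\big)\le4m\,e^{-T^2/64}.
\end{equation}
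Conversely, if $t\in[T/3,2T]$, then \eqref{eq:tau} and \eqref{eq:norm} show that
\[
\Pro(X\in A\mid\xi)\ge\tail((1+\eta)t)-2e^{-c\sqrt n}.
\]
The last term is negligible, because
$\tail((1+\eta)t)\ge e^{-5T^2}\ge e^{-5n^{1/10}}$. Moreover,
$\phi(x)/\tail(x)\le x+1$ for $x\ge0$, so that
\[
\gamma_n(H(\xi))=\tail((1-\eta)t)\le e^{16\eta T^2}\,\tail((1+\eta)t).
\]
As $\eta T^2\le n^{-1/8}$, we obtain
$\gamma_n(H(\xi))\le(1+Cn^{-1/8})\,\Pro(X\in A\mid\xi)$ for almost all $\xi$, and
hence
\begin{equation}\label{eq:mass}
\Pro\big(G\in H(\xi)\big)\le(1+Cn^{-1/8})\,m.
\end{equation}

We carry out this construction for each cap $A_j$ and apply
Corollary~\ref{cor:transfer} to the events $\{X\in A_j\}$. By \eqref{eq:miss}
and \eqref{eq:mass},
\[
1-\sigma(A_1\cup\dots\cup A_N)\ge
\exp\big(-(1+\varepsilon_{T/4})(1+Cn^{-1/8})\lambda\big)-4\lambda e^{-T^2/64}.
\]
With $c=1/512$, the hypothesis of the theorem implies $\lambda\le T^2/128$. The
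right-hand side is then at least
$e^{-\lambda}\big(1-C\lambda(n^{-1/8}+e^{-T^2/128})\big)$. Since
$e^{-T^2/128}\le m^{1/512}+Cn^{-1/8}$, the proof is complete.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:modulus}]
We have $\mu(a)=\int w(y)f_p(y+a)\,\dint y$. The density $f_p$ is absolutely
continuous with $f_p'=-wf_p$, so Fubini's theorem gives the formula for $\mu'$.
Below we use that $|y|+|a|\le\max\{|y|,1\}e^{|a|}$, and that
$\E\max\{|Y_1|,1\}^r\le1+2p$ for $0\le r\le2p$ by \eqref{eq:moments}.

If $p\ge2$, the mean value theorem gives
$|w(y-a)-w(y)|\le p|a|(|y|+|a|)^{p-2}$. Therefore
\[
\E\big(w(Y_1-a)-w(Y_1)\big)^2\le p^2a^2\,(1+2p)\,e^{2p|a|}
\le3p^2|a|\,e^{3p|a|}.
\]
If $1\le p\le2$, then $|w(y-a)-w(y)|\le2|a|^{p-1}\le2e^{|a|}$ for $a\neq0$. This
difference has constant sign in $y$, and $\mu(0)=0$, so
$\E|w(Y_1-a)-w(Y_1)|=|\mu(a)|$. Furthermore,
\[
|\mu'(u)|\le\E\big[(|Y_1|+|u|)^{p-1}|Y_1|^{p-1}\big]\le5e^{|u|},
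\]
which gives $|\mu(a)|\le5|a|e^{|a|}$. The second moment is thus at most
$10|a|e^{2|a|}$.
\end{proof}

\end{document}
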